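\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\hs}{\widehat\sigma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[A planning problem for lattice gases]{A planning problem with congestion for lattice gases and a proof of the Derrida--Gerschenfeld conjecture on extreme currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation principle for one-dimensional reversible lattice gases at all scales between the diffusive and the ballistic one. The interaction is any finite range potential, and no gradient condition, monotonicity or integrability is assumed. The rate is the action of a first-order planning problem, with congestion given by the concave envelope of the mobility. It follows that a current $Q$ with $\sqrt T\ll Q\ll T$ is observed in time $T$ with probability $\exp(-(\Phi+o(1))Q^3/T)$. This proves, with the sharp constant, the cubic law conjectured by Derrida and Gerschenfeld.
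\end{abstract}
\maketitle

\section{Introduction}

We show that the extreme fluctuations of the current in a one-dimensional diffusive lattice gas are governed by an optimal transport problem with congestion. As a consequence, we prove the conjecture of Derrida and Gerschenfeld \cite{DG2} that the distribution of the current has a cubic tail, and we identify the constant in the exponent.

The planning problem viewpoint comes from Lions and Souganidis \cite{LS}. They treat a far tail of the KPZ equation as the vanishing viscosity limit of a mean field game, with a convex first-order planning problem as the limit. They obtain the difficult inequality between the costs from the convergence of the evolutions, by pairing the density with its multiplier. We study a similar limit for particle systems, where the viscosity has to be removed at the same time as the lattice.

We first describe the model. For $\eta\in\{0,1\}^\Z$, let $\eta^x$ be the configuration with $\eta_x$ and $\eta_{x+1}$ exchanged, and let $\nabla_xf(\eta)=f(\eta^x)-f(\eta)$ and $\tau_xf(\eta)=f(\eta_{x+\cdot})$. A function is local if it depends on finitely many sites. For local $f$, the formal sum $\Gamma_f=\sum_y\tau_yf$ has well defined increments $\nabla_x\Gamma_f$. We fix a Hamiltonian $\cH=\Gamma_U$, with $U$ local, and a local function $c>0$ such that
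\begin{equation}\label{db}
c(\eta)=c(\eta^0)e^{-\nabla_0\cH(\eta)}.
\end{equation}
The lattice gas, or Kawasaki dynamics, is the Markov process in which $\eta$ jumps to $\eta^x$ at rate $c_x=\tau_xc$. The case $U=0$, $c=1$ is the symmetric exclusion process. If $\av{\cdot}_\rho$ is the expectation under the Gibbs measure $\mu_\rho$ of density $\rho\in[0,1]$, the mobility is given by the Green--Kubo formula (see \cite{Sp})
\begin{equation}\label{GK}
\sigma(\rho)=\inf_{f\ \mathrm{local}}\av{c\,(\eta_0-\eta_1+\nabla_0\Gamma_f)^2}_\rho .
\end{equation}
We denote by $\hs$ the smallest concave function on $[0,1]$ which lies above $\sigma$.

Let $Q_x(s)$ be the net number of jumps from $x$ to $x+1$ up to time $s$. The height function is defined by $H_s(0)=Q_0(s)$ and $H_s(x-1)-H_s(x)=\eta_x(s)$, so that $H_s(x)=H_0(x)+Q_x(s)$. We consider integers $N\to\infty$ and times $T=T_N$ subject only to
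\begin{equation}\label{reg}
v:=N/T\to0\quad\text{and}\quad Nv=N^2/T\to\infty ,
\end{equation}
and we set
\[
a_N=N^3/T\quad\text{and}\quad h_N(t,x)=N^{-1}H_{Tt}(Nx).
\]
The last formula is used for $x\in\Z/N$ and $t\in\Z/\lceil T\rceil$, and $h_N$ is interpolated affinely in each variable. Thus $h_N$ belongs to the space $\cX$ of continuous $h:[0,1]\times\R\to\R$ with $-1\le\pt_xh\le0$, which we endow with the topology of local uniform convergence. The density and the current of $h\in\cX$ are $\rho=-\pt_xh$ and $j=\pt_th$, and they satisfy $\pt_t\rho+\pt_xj=0$.

When $\ep=T/N^2$ is fixed, the macroscopic fluctuation theory \cite{MFT} assigns to $(\rho,j)$ the cost
\begin{equation}\label{visc}
a_N\int_0^1\!\!\int_\R\frac{(j+\ep D(\rho)\pt_x\rho)^2}{2\sigma(\rho)}\,dx\,dt,
\end{equation}
where $D$ is the diffusivity. Under \eqref{reg} we have $\ep\to0$, and the relevant functional turns out to be
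\begin{equation}\label{act}
\cA(h)=\int_0^1\!\!\int_\R\frac{j^2}{2\hs(\rho)}\,dx\,dt ,
\end{equation}
with $0/0=0$, and $\cA(h)=\infty$ if $\pt_th\notin L^2$. Given $h_0$, we set $I(h)=\cA(h)$ if $h(0,\cdot)=h_0$ and $I(h)=\infty$ otherwise. Formally, the minimizers solve the first-order mean field game system
\begin{equation}\label{EL}
\pt_tu+\tfrac12\hs'(\rho)(\pt_xu)^2=0,\qquad \pt_t\rho+\pt_x(\hs(\rho)\pt_xu)=0 .
\end{equation}

Our first theorem is the large deviation principle.

\begin{thm}\label{main}
Assume \eqref{reg}. Let the initial configurations be deterministic, possibly depending on $N$, with $h_N(0,\cdot)\to h_0$ locally uniformly. Then $I$ has compact sublevel sets and, for every Borel set $B\subset\cX$,
\[
-\inf_{B^\circ}I\le\liminf\frac{\log\P(h_N\in B)}{a_N}\le\limsup\frac{\log\P(h_N\in B)}{a_N}\le-\inf_{\overline B}I .
\]
\end{thm}

The ratio $N/T$ may tend to $0$ arbitrarily slowly, so the theorem cannot be obtained by letting $\ep\to0$ in \eqref{visc}. The main difficulty is that the density can oscillate, at a negligible diffusive cost, on all scales between $T/N$ and $N$. The two-block estimate of hydrodynamic theory is therefore not available on the scale $N$. The same oscillations produce the concave envelope, which may differ from $\sigma$. For example, $U=0$ and $c=1+a(\eta_{-1}+\eta_2)$ give $\sigma=2\rho(1-\rho)(1+2a\rho)$, which is not concave if $a>1/2$. We replace the two-block estimate by a comparison principle for the microscopic height, which holds although the dynamics need not preserve any order.

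The motivation for Theorem~\ref{main} is the problem of the current out of a step. Derrida and Gerschenfeld \cite{DG1} found, by the Bethe ansatz, the tail $\exp(-\pi^2Q^3/12T)$ for the symmetric exclusion process with Bernoulli initial data. In \cite{DG2} they argued, on the basis of \eqref{visc}, that the decay $\exp(-CQ^3/T)$ is generic, for both random (annealed) and fixed (quenched) initial configurations. Meerson and Sasorov \cite{MS} proposed that, for concave $\sigma$, the constant is found by dropping the diffusion from \eqref{visc}. The available rigorous results, which concern symmetric exclusion and the related interchange process, are recalled in section~5.

For the step $h_0(x)=\rho_-x_--\rho_+x_+$, where $x_\pm=\max(\pm x,0)$, we introduce the planning problems
\begin{equation}\label{plan}
\Phi(\rho_-,\rho_+)=\inf\{I(h):h(1,0)\ge1\},\qquad \Theta(\rho_-,\rho_+)=\inf\{I(h):h(1,1)\ge0\}.
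\end{equation}

\begin{thm}\label{main2}
Assume \eqref{reg}. Let $\eta$ be a configuration whose averages over $[-n,0]$ and $[1,n]$ converge, as $n\to\infty$, to $\rho_->0$ and $\rho_+<1$ respectively.

(i) $0<\Phi(\rho_-,\rho_+)<\infty$ and
\[
\lim\frac{T}{N^3}\log\P_\eta(Q_0(T)\ge N)=-\Phi(\rho_-,\rho_+).
\]

(ii) Let $\nu$ be any initial law such that $\nu(\eta=1\text{ on }[-n,0],\ \eta=0\text{ on }[1,n])\ge e^{-Cn}$ for all $n\ge1$. Then
\[
\lim\frac{T}{N^3}\log\P_\nu(Q_0(T)\ge N)=-\Phi(1,0).
\]

(iii) If $\hs$ is strictly concave, the first problem in \eqref{plan} has a unique minimizer, and $h_N$ converges to it in probability under $\P_\eta(\,\cdot\,|\,Q_0(T)\ge N)$.

(iv) Let $\rho_+>0$, and let $X$ be the trajectory of the rightmost particle of $\eta$ in $(-\infty,0]$. Then $0<\Theta(\rho_-,\rho_+)<\infty$ and $TN^{-3}\log\P_\eta(X(T)>N)\to-\Theta(\rho_-,\rho_+)$.
\end{thm}

Part (ii) applies when the two half-lines are in equilibrium at any densities in $(0,1)$, and the constant does not depend on these densities. Since the sequence in \eqref{reg} is arbitrary, a diagonal argument gives the statement in the order of limits of \cite{DG2}, namely
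\[
\lim_{q\to\infty}\limsup_{T\to\infty}\Big|\frac{\log\P(Q_0(T)\ge q\sqrt T)}{q^3\sqrt T}+\Phi\Big|=0 .
\]

Section~2 treats the mobility and the planning problem. Section~3 contains the estimates for the particle system, including the comparison principle. We prove Theorem~\ref{main} in section~4. Section~5 reviews earlier work on the current and gives the proof of Theorem~\ref{main2}.

\subsection*{Notation}
We fix $r\ge2$ such that $c$ and $\nabla_0\cH$ depend only on the sites in $[-r,r]$ and $U$ has range at most $r$. We write $e=\eta_0-\eta_1$ and $e_x=\tau_xe$. For local $G$, we set $A_\ell G=(2\ell+1)^{-1}\sum_{|y|\le\ell}\tau_yG$, $\rho_\ell=A_\ell\eta_0$ and $G^{[\ell]}=|A_\ell G-\av{G}_{\rho_\ell}|$. The relative entropy is denoted by $\Ent$, and $\Psi(z)=z\log z-z+1$. A \emph{field} is a smooth compactly supported function on $[0,1]\times\R$.

\section{The planning problem}

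We first solve the cell problem behind \eqref{GK}. We then show that \eqref{act} is the relaxation of the same functional with $\sigma$ in place of $\hs$, and we study \eqref{plan}.

\subsection*{The equilibrium measures}
The following facts are standard consequences of the transfer matrix representation. For each $\lambda\in\R$, the Hamiltonian $\cH-\lambda\sum_x\eta_x$ has a unique Gibbs measure, which is exponentially mixing. Its density is an increasing homeomorphism from $\R$ onto $(0,1)$, with inverse $\lambda(\rho)$, and $\min(\rho,1-\rho)\le Ce^{-|\lambda|}$. With $\mu_0$ and $\mu_1$ the point masses on the constant configurations, $\rho\mapsto\mu_\rho$ is weakly continuous on $[0,1]$. For local $G$, we have $\frac{d}{d\lambda}\av{G}=\sum_y\Cov(G,\eta_y)$. Finally, the partition functions $Z_n$ of $n$ sites with free boundary satisfy $Z_{n-1}/Z_n\to\beta$, where $\beta$ is a positive, bounded, continuous and strictly decreasing function of $\lambda$.

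We also have, for every local $G$,
\begin{equation}\label{erg}
\lim_{\ell\to\infty}\max_{\rho\in[0,1]}\av{(G^{[\ell]})^2}_\rho=0 .
\end{equation}
Indeed, the $L^2(\mu_\rho)$ norm of $\sum_{y=1}^n(\tau_yG-\av G_\rho)$ is subadditive in $n$, continuous in $\rho$, and $o(n)$ for each $\rho$. By compactness it is $o(n)$ uniformly in $\rho$. Applying this to $G$ and $\eta_0$ gives \eqref{erg}.

A \emph{form} is a function $\omega$ with $\omega(\eta^0)=-\omega(\eta)$. We write $(\omega,\omega')_\rho=\av{c\,\omega\omega'}_\rho$, and $\|\cdot\|_\rho$ for the associated norm. By \eqref{db},
\begin{equation}\label{ibp}
\av{c\,\omega G}_\rho=-\tfrac12(\omega,\nabla_0G)_\rho,\quad\text{and, in particular,}\quad\av{c\,\omega}_\rho=0 .
\end{equation}
Let $\mathcal E=\{\nabla_0\Gamma_f:f\text{ local}\}$. The integral of $\omega$ along a finite path $\eta^{(i+1)}=(\eta^{(i)})^{x_i}$ is $\sum_i\tau_{x_i}\omega(\eta^{(i)})$, and $\omega$ is \emph{closed} if its integral along every loop vanishes almost surely. We use the following two published results.

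\smallskip
(A) (Georgii \cite{Ge}.) A translation invariant probability measure under which $c\nabla_0G$ has mean zero for every local $G$ is a mixture of the $\mu_\rho$, $\rho\in[0,1]$.

\smallskip
(B) (Varadhan and Yau \cite{VY}; see \cite[Appendix 3]{KL} for product measures.) If $0<\rho<1$, every closed form in $L^2(\mu_\rho)$ is the sum of a constant multiple of $e$ and an element of the $L^2(\mu_\rho)$-closure of $\mathcal E$.

\smallskip
The mixing assumption of \cite{VY} holds for every finite range interaction in dimension one.

\subsection*{The cell problem}
Let $\mathcal G$ be the space of local forms $\alpha$ such that $c\alpha=g-\tau_1g$ for some local $g$, and let
\[
\Pi(\rho)=\frac12\int_{-\infty}^{\lambda(\rho)}\sigma\,d\lambda .
\]
The integral converges, since $\sigma\le\av{ce^2}_\rho\le Ce^{-|\lambda|}$. The next proposition is a version of Varadhan's fluctuation-dissipation decomposition, in which all the terms are local and independent of the density.

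\begin{prop}\label{cell}
The mobility is continuous on $[0,1]$ and positive in $(0,1)$. For each $\delta\in(0,1)$ there exist local functions $f,g$ and local forms $\alpha,\omega$ such that
\[
\theta:=e+\nabla_0\Gamma_f=\alpha+\omega,\qquad c\alpha=g-\tau_1g,
\]
and, for all $\rho\in[0,1]$ and some $C$ independent of $\delta$,
\begin{equation}\label{cell1}
\|\omega\|_\rho\le\delta\quad\text{and}\quad|\av g_\rho-\Pi(\rho)|\le C\delta .
\end{equation}
If $\theta'$ is such a form for $\delta'$, then
\begin{equation}\label{cell2}
|(\theta,\theta')_\rho-\sigma(\rho)|\le\delta\delta' .
\end{equation}
\end{prop}

We call $\theta$ a \emph{$\delta$-corrector}.

\begin{proof}
\emph{Step 1.} Let $\alpha\in\mathcal G$. We apply \eqref{ibp} to $G=\sum_{|y|\le n}\tau_yf$ and to $G=\sum_{|y|\le n}y\eta_y$, sum by parts, and let $n\to\infty$. This gives
\begin{equation}\label{orth}
(\alpha,\nabla_0\Gamma_f)_\rho=0\quad\text{and}\quad(\alpha,e)_\rho=2\sum_y\Cov(g,\eta_y)=2\frac{d}{d\lambda}\av g_\rho .
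\end{equation}

\emph{Step 2.} We construct elements of $\mathcal G$. For a word $\xi$ on a finite interval $\Lambda$, let $\cH(\xi)$ be the sum of the terms $\tau_yU$ supported in $\Lambda$, and let $\chi_\xi=e^{\cH(\xi)}\mathbf 1_{\{\eta|_\Lambda=\xi\}}$. Consider a path $\mathfrak p=(\xi_0,\dots,\xi_m)$ of words, with $\xi_{i+1}=\xi_i^{x_i}$ and the $x_i$ at distance more than $r$ from the ends of $\Lambda$. By \eqref{db},
\[
\alpha_{\mathfrak p}=c^{-1}\sum_i\tau_{-x_i}(\chi_{\xi_i}-\chi_{\xi_{i+1}})
\]
is a form. Moreover, $c\alpha_{\mathfrak p}$ differs from $\chi_{\xi_0}-\chi_{\xi_m}$ by a function of the type $g-\tau_1g$. The Gibbs property gives, for every square integrable form $\omega$,
\begin{equation}\label{circ}
(\alpha_{\mathfrak p},\omega)_\rho=2\Big\langle\chi_{\xi_0}\int_{\mathfrak p}\omega\Big\rangle_\rho .
\end{equation}
If $\mathfrak p$ is a loop, then $\alpha_{\mathfrak p}\in\mathcal G$.

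Loops carry no current. To find elements of $\mathcal G$ which do, we adapt Widom's insertion method \cite{Wi}; for the related construction of gradient models see Nagahata \cite{Na}. Let $p\ge1$. For a word $\zeta$ on $[-4r,4r]$, let $\zeta'$ and $\zeta''$ be the words on $[-4r,4r+p]$ obtained by inserting $p$ zeros after the site $0$ and after the site $1$ respectively. If $\zeta_1=0$, then $\zeta'=\zeta''$. If $\zeta_1=1$, a path $\mathfrak p(\zeta)$, in which one particle makes $p$ steps to the left, leads from $\zeta'$ to $\zeta''$.

Let $g_p=\sum_\zeta e^{-\cH(\zeta)}\chi_{\zeta'}$. This is the indicator of $\{\eta_1=\dots=\eta_p=0\}$ times the exponential of the energy of insertion. Therefore $\sum_\zeta e^{-\cH(\zeta)}\chi_{\zeta''}=\tau_1g_p$, and
\[
\alpha_p:=\sum_{\zeta:\,\zeta_1=1}e^{-\cH(\zeta)}\alpha_{\mathfrak p(\zeta)}\in\mathcal G .
\]
In a box of $n$ sites, the mean of $g_p\eta_{p+1}$ is $Z_{n-p}/Z_n$ times the mean of $\eta_1$ in a box of $n-p$ sites. Hence, by \eqref{circ},
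\begin{equation}\label{ins}
(\alpha_p,e)_\rho=-2p\av{g_p\eta_{p+1}}_\rho=-2p\rho\beta^p\quad\text{for }0<\rho<1 .
\end{equation}

\emph{Step 3.} Let $\nu$ be a probability measure on $[0,1]$. We claim that $\mathcal E+\mathcal G$ is dense in the Hilbert space of forms with the inner product $\int(\cdot,\cdot)_\rho\,\nu(d\rho)$. Forms vanish on the constant configurations, so only $\rho\in(0,1)$ matters.

Let $\omega$ be orthogonal to $\mathcal E+\mathcal G$. Since $\Lambda$ is arbitrary in \eqref{circ}, $\omega$ is closed under $\mu_\rho$ for $\nu$-a.e.\ $\rho$. If $\psi\in C^1([0,1])$, then $\nabla_0\Gamma_{f\psi(\rho_\ell)}\to\psi(\rho)\nabla_0\Gamma_f$ boundedly and $\mu_\rho$-a.s.\ as $\ell\to\infty$, because an exchange modifies only two translates of $\rho_\ell$, each by $O(1/\ell)$. It follows that, for $\nu$-a.e.\ $\rho$, $\omega$ is $(\cdot,\cdot)_\rho$-orthogonal to $\mathcal E$.

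By (B), $\omega=\kappa(\rho)e$ modulo the closure of $\mathcal E$. Then \eqref{orth} and \eqref{ins} give $(\omega,\alpha_p)_\rho=p\beta^{p-1}(\omega,\alpha_1)_\rho$. Thus the finite signed measure $(\omega,\alpha_1)_\rho\,\nu(d\rho)$ annihilates all the polynomials in the bounded injective function $\beta$, and it must vanish. Hence $\kappa=0$ a.e. So $\omega$ lies in the closure of $\mathcal E$ and is orthogonal to it, that is, $\omega=0$.

\emph{Step 4.} Consider the continuous functions on $[0,1]$ which lie above $\rho\mapsto\|e+\nabla_0\Gamma_f-\alpha\|_\rho^2$ for some local $f$ and some $\alpha\in\mathcal G$. They form a convex set. If none of them were everywhere less than $\delta^2$, the Hahn--Banach theorem would give a probability measure $\nu$ against which they all have integral at least $\delta^2$. This contradicts Step~3, and we obtain $f,\alpha,\omega$ with $\|\omega\|_\rho\le\delta$ for all $\rho$.

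Let $\theta_\rho$ be the $(\cdot,\cdot)_\rho$-projection of $e$ on $\mathcal E^\perp$, so that $\sigma(\rho)=\|\theta_\rho\|^2_\rho$. By \eqref{orth}, $\theta-\theta_\rho$ is the projection of $\omega$ on the closure of $\mathcal E$, and \eqref{cell2} follows. In particular, $\sigma$ is a uniform limit of continuous functions. It is positive in $(0,1)$, since $(\alpha_1,\theta_\rho)_\rho=(\alpha_1,e)_\rho\ne0$. Finally,
\[
\Big|2\frac{d}{d\lambda}\av g_\rho-\sigma(\rho)\Big|=|(\omega,\theta_\rho)_\rho|\le C\delta e^{-|\lambda|/2}.
\]
We normalize $g$ by $\av g_0=0$ and integrate in $\lambda$ to get \eqref{cell1}.
\end{proof}

\subsection*{The variational problems}
For a field $E$ and $h\in\cX$, let
\[
[E,h]=\int_\R\big((Eh)(1,x)-(Eh)(0,x)\big)dx-\iint h\,\pt_tE ,
\]
which equals $\iint E\,\pt_th$ when $h$ is locally Lipschitz. Then
\begin{equation}\label{dual}
\cA(h)=\sup_E\Big\{[E,h]-\frac12\iint E^2\,\hs(-\pt_xh)\Big\}.
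\end{equation}
Indeed, if the supremum is finite, then $\pt_th\in L^2$, because $\hs$ is bounded. One may then use bounded measurable $E$ with compact support and maximize pointwise. The integrand of \eqref{act} is convex in $(\rho,j)$, and so $\cA$ is convex.

We say that $h\in\cX$ is \emph{tame} if it is Lipschitz, $h(0,\cdot)=h_0$, $j$ has compact support, and $\rho$ takes values in a compact subset of $(0,1)$ a.e.\ on $\{j\neq0\}$. We write $\cA_\sigma$ for \eqref{act} with $\sigma$ in place of $\hs$.

\begin{prop}\label{relax}
If $I(h)<\infty$, there are tame $h^k\to h$ in $\cX$ with $\limsup\cA_\sigma(h^k)\le I(h)$.
\end{prop}

\begin{proof}
We modify $h$ four times. Each modification is arbitrarily small in $\cX$.

First, the function $x\mapsto\sup_t|h(t,x)-h_0(x)|$ is Lipschitz and square integrable, so it vanishes at infinity. The median $\med(h-\ep,h_0,h+\ep)$ is therefore equal to $h_0$ for large $|x|$. At almost every point, either its time derivative is zero or its gradient is that of $h$. So this replacement does not increase the action.

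Second, we replace $h$ by $(1-\ep)h-\ep x/2$, extend it to be constant in time for $t<0$ and for $t>1$, and mollify. By convexity, $\cA$ does not increase. We then interpolate affinely on a fine grid of right triangles with legs parallel to the axes, which changes $\cA$ by as little as we wish. The density now stays in a compact subset of $(0,1)$, and $j\ne0$ on finitely many triangles only.

Third, consider a triangle $\mathcal T$ on which the density and the current are $\rho$ and $j\neq0$. Choose $\rho_1,\rho_2\in(0,1)$ and $a\in[0,1]$ such that $\rho=a\rho_1+(1-a)\rho_2$ and $b=a\sigma(\rho_1)+(1-a)\sigma(\rho_2)$ is close to $\hs(\rho)$. With $j_i=j\sigma(\rho_i)/b$, we have
\[
aj_1+(1-a)j_2=j\quad\text{and}\quad a\frac{j_1^2}{\sigma(\rho_1)}+(1-a)\frac{j_2^2}{\sigma(\rho_2)}=\frac{j^2}{b}.
\]
There is a periodic sawtooth function $z\ge0$ on $\R^2$ whose gradient takes the two values $(j_i-j,\rho-\rho_i)$ in the proportions $a$ and $1-a$. On $\mathcal T$ we add to $h$ the function $\min(m^{-1}z(m\,\cdot),\ \kappa\operatorname{dist}(\cdot,\pt\mathcal T))$, where $0<\kappa<\min(\rho,1-\rho)$. As $m\to\infty$, the contribution of $\mathcal T$ to $\cA_\sigma$ tends to $|\mathcal T|j^2/2b$.

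Fourth, we restore the initial condition. Fix $M$, after the first modification, so large that the current of all the later functions vanishes for $|x|\ge M-1$. Let $\ep=\max_{|x|\le M}|h(0,x)-h_0(x)|$. We replace $h$ by $\med(h-\ep,h_0,h+\ep)$ for $|x|\le M$ and by $h_0$ for $|x|\ge M$. The result is tame and, as in the first step, $\cA_\sigma$ has not increased.
\end{proof}

\begin{prop}\label{step}
Let $h_0$ be the step with $\rho_->0$ and $\rho_+<1$.

(i) $\Phi$ and $\Theta$ are finite, and they do not change if the inequalities in \eqref{plan} are made strict. Moreover, $\Phi>0$, and $\Theta>0$ if $\rho_+>0$.

(ii) Every $h\in\cX$ with $h(0,0)=0$ and $h(1,0)\ge1$ satisfies $\cA(h)\ge\Phi(1,0)$.

(iii) If $\hs$ is strictly concave, the problem defining $\Phi$ has at most one minimizer.
\end{prop}

\begin{proof}
(i) Let $\kappa=\frac12\min(\rho_-,1-\rho_+)$ and $h^*=h_0+t^2(3-\kappa|x|)_+$. Where the current of $h^*$ is not zero, it is $O(t)$ and the density lies in $[\kappa t^2,1-\kappa t^2]$. By concavity, $\hs(\rho)\ge C^{-1}\min(\rho,1-\rho)$, and hence $I(h^*)<\infty$. Since $h^*$ satisfies both constraints strictly, convex combinations with $h^*$ give the second claim. If $h(1,x_0)-h_0(x_0)\ge b>0$, then $h(1,x)-h_0(x)\ge b-|x-x_0|$, and so $\iint j^2\ge2b^3/3$. This gives the positivity.

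(ii) We have $h(0,x)\le x_-$. Thus $\max(h,x_-)$ is admissible for $\Phi(1,0)$, and its action is at most $\cA(h)$.

(iii) Let $(\rho_i,j_i)$, $i=1,2$, be two minimizers with midpoint $(\rho,j)$. The convexity inequality for the integrand is then an equality a.e. Where $j=0$, this forces $j_1=j_2=0$. Where $j\neq0$, let $E=j/\hs(\rho)$ and average the inequalities $j_i^2/2\hs(\rho_i)\ge Ej_i-E^2\hs(\rho_i)/2$. Equality requires $\rho_1=\rho_2$ and $j_i=E\hs(\rho_i)$. Hence $j_1=j_2$ a.e., and the two heights coincide.
\end{proof}

\section{Uniform estimates for the controlled dynamics}

All the estimates of this section are uniform in the initial configuration. Proposition~\ref{diss} bounds the entropy dissipation in a window by the cost of a control. It yields local equilibrium (Proposition~\ref{leq}) and bounds on the current (Proposition~\ref{curr}). Proposition~\ref{pair} pairs the current with a multiplier, and Proposition~\ref{comp} is the comparison principle.

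A \emph{controlled law} $\P'$ is a law of the process on a time interval $[0,t]$, with a deterministic initial configuration, under which the exchange at $x$ has a predictable intensity $c_x'$. We take $c_x'=c_x$ when $\eta_x=\eta_{x+1}$. Its costs are
\[
k_x(s)=\E'[c_x\Psi(c'_x/c_x)],\qquad K_n=\int_0^t\sum_xe^{-|x|/n}k_x\,ds,\qquad K=\int_0^t\sum_xk_x\,ds .
\]
By the Girsanov theorem for point processes \cite{Ja}, every $\P'$ with $\Ent(\P'|\P)<\infty$ is a controlled law with $K\le\Ent(\P'|\P)$. The same holds relative to other bounded rates. We will often use Young's inequality
\begin{equation}\label{young}
c'y\le c\Psi(c'/c)+c(e^y-1)\quad\text{for }y\in\R .
\end{equation}

\subsection*{The entropy dissipation}
Let $\pi$ be the product of the counting measure for $H(0)$ and of $\mu_{1/2}$ for $\eta$. The exchange at $x$ acts on heights by adding $e_x$ to $H(x)$, and it preserves $c_x\pi$. Let $\mathcal F_m$ be generated by $H(0)$ and the $\eta_y$ with $|y|\le m$. Let $F_m(s)$ be the density on $\mathcal F_m$, with respect to $\pi$, of the law of the height at time $s$ under $\P'$. For $|x|\le m-r$, set
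\[
d_{x,m}(s)=\frac12\int c_x\big(\nabla_x\sqrt{F_m}\big)^2d\pi .
\]
This is the squared Hellinger distance on $\mathcal F_m$ between two measures which do not depend on $m$. Hence it is bounded and nondecreasing in $m$.

The next estimate follows the method of Holley and Stroock \cite{HS} and Fritz \cite{Fr}. We need it for heights and with a control.

\begin{prop}\label{diss}
There are $C$ and $n_0$, depending only on $c$ and $U$, such that, for $n\ge n_0$,
\begin{equation}\label{diss1}
\int_0^t\sum_{|x|\le n}d_{x,2n}\,ds\le C(n+t/n+K_n).
\end{equation}
Moreover, let $|x|\le n$, let $\omega$ be a local form, and let $W$ be invariant under the exchange at $x$. If $W$ and $\tau_x\omega$ are $\mathcal F_{2n}$-measurable, then at each time
\begin{equation}\label{diss2}
\big|\E'[W\tau_x(c\omega)]\big|^2\le2\,\E'[W^2\tau_x(c\omega^2)]\,d_{x,2n}.
\end{equation}
\end{prop}

\begin{proof}
We have $\E'[W\tau_x(c\omega)]=-\frac12\int W\tau_x(c\omega)\nabla_xF_{2n}\,d\pi$, and \eqref{diss2} follows from the Cauchy--Schwarz inequality.

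For $m\ge r$, let $S_m=\int F_m\log F_m\,d\pi$ and $y_x=\nabla_x\log F_m$. Then
\[
\dot S_m=\sum_{|x|\le m+1}\E'[c_x'y_x].
\]
To justify this and the computation below, one first reduces $H(0)$ modulo a large integer, which makes $\mathcal F_m$ finite, and replaces $F_m$ by $F_m+\iota$ in $S_m$ and $y_x$. One lets $\iota\to0$ in the time integrated inequality for $S_m$, and removes the modulus from \eqref{diss1} by Fatou's lemma.

For $|x|\le m-r$, \eqref{young} with $y=y_x/2$ gives $\E'[c_x'y_x]\le2k_x-2d_{x,m}$.

Let $m-r<|x|\le m+1$ and $\ep\in(0,1/4]$. Write $F=F_{m+2r}$, and let $F^x$ and $F_m^x$ be the values after the exchange at $x$. Then
\[
\E'[c_x(e^{\ep y_x}-1)]=\int_{\{y_x>0\}}c_x\big[(F-F^x)(1-e^{-\ep y_x})+F(e^{\ep y_x}+e^{-\ep y_x}-2)\big]d\pi .
\]
The one-site conditional probabilities of $\mu_{1/2}$ are bounded below. Hence $F\le CF_m$, that is, $Fe^{y_x}\le CF_m^x$. The bracket is therefore at most
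\[
2\ep y_x\sqrt F\,|\nabla_x\sqrt F|+C\ep^2Fe^{y_x}\le C\ep\sqrt{F_m^x}\,|\nabla_x\sqrt F|+C\ep^2F_m^x ,
\]
and \eqref{young} with $y=\ep y_x$ gives
\[
\E'[c_x'y_x]\le\ep^{-1}(k_x+d_{x,m+2r})+C\ep .
\]

We multiply the resulting inequality for $\dot S_m$ by $n^{-1}e^{-m/n}$ and sum over $m\ge r$. A given $x$ is a boundary bond for at most $r+1$ values of $m$. The corresponding dissipation terms add up to at most $C(n\ep)^{-1}e^{-|x|/n}d_{x,|x|+3r}$. On the other hand, by monotonicity,
\[
\sum_{m\ge|x|+3r}n^{-1}e^{-m/n}d_{x,m}\ge C^{-1}e^{-|x|/n}d_{x,|x|+3r}.
\]
Choosing $\ep$ to be a large constant times $1/n$, we absorb the boundary dissipation and find
\[
\sum_m\frac{e^{-m/n}}n\int_0^t\sum_{|x|\le m-r}d_{x,m}\,ds\le\sum_m\frac{e^{-m/n}}n\big(S_m(0)-S_m(t)\big)+C(K_n+t/n).
\]
By monotonicity again, the left side bounds a fixed multiple of the left side of \eqref{diss1}. We have $S_m(0)\le Cm$. Finally, $-S_m(t)$ is at most the Shannon entropy of $Q_0(t)$, which is at most
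\[
C\log(2+\E'|Q_0(t)|)\le C\log(2+t+K_n)\le C(n+t/n+K_n).\qedhere
\]
\end{proof}

\begin{prop}\label{leq}
Along any sequence of controlled laws with $n\to\infty$, $t\to\infty$ and $K_n=o(nt)$, and for every local $G$,
\[
\limsup\frac1{(2n+1)t}\int_0^t\sum_{|x|\le n}\E'[\tau_xG]\,ds\le\max_{\rho\in[0,1]}\av G_\rho .
\]
\end{prop}

\begin{proof}
Any limit point of the space-time averaged laws of $\eta$ is translation invariant. By \eqref{diss1} and \eqref{diss2} with $W=1$, it gives mean zero to $c\omega$ for every local form $\omega$. We conclude by (A).
\end{proof}

\subsection*{The current}
Given a field $E$ and a corrector $\theta$, we set
\begin{equation}\label{phi}
\varphi_x(s)=vE(s/T,x/N)\,\tau_x\theta\quad\text{for }s\le T,
\end{equation}
and $\varphi_x(s)=0$ for $s>T$. The law $\widetilde\P$ of the Markov process with the rates $\tilde c_x=c_xe^{\varphi_x}$ is said to be \emph{driven} by $(E,\theta)$.

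\begin{prop}\label{curr}
(i) Under $\P$, the sequence $h_N$ is exponentially tight in $\cX$ at speed $a_N$.

(ii) Given $E$, $\theta$ and $b\in\R$, there is $C$ such that, for $N$ large, all $x$ and $0\le s-s_0\le v^{-2}$,
\[
\widetilde\E\big[e^{bv(Q_x(s)-Q_x(s_0))}\,\big|\,\eta(s_0)\big]\le C .
\]
\end{prop}

\begin{proof}
For any controlled law, $\E'Q_x(t)=\int_0^t\E'[c_x'e_x]ds$ and $|Q_0-Q_x|\le|x|$. Moreover, $\E'|c_x'-c_x|\le C(\sqrt{k_x}+k_x)$, while $|\E'[c_xe_x]|\le C\sqrt{d_{x,2n}}$ by \eqref{diss2}. Averaging over $|x|\le n$ and using \eqref{diss1}, we find, for $n\ge n_0$,
\begin{equation}\label{mean}
|\E'Q_0(t)|\le C\big(n+t/n+\sqrt{tK_n/n}+K_n/n\big).
\end{equation}

(i) Let $\ep,b>0$ and $t\le bT$, and let $B$ be one of the events $\{\pm Q_0(t)\ge\ep N\}$. We apply \eqref{mean} to $\P(\cdot|B)$, for which $K\le-\log\P(B)$, taking for $n$ a small multiple of $\ep N$. Since $T/N=o(N)$, we obtain, for $N$ large,
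\[
-\log\P(B)\ge C^{-1}a_N\min(\ep^3/b,\ \ep^2/v).
\]
This holds for every initial configuration, and hence at every site and for every starting time. A compact set contains $O(N^3)$ points of the interpolation grid, and $a_N\ge N$. A union bound now shows that, for all $M$ and $\ep$,
\[
\lim_{b\to0}\limsup_{N\to\infty}\frac1{a_N}\log\P\Big(\sup_{|t-t'|\le b,\,|x|\le M}|h_N(t,x)-h_N(t',x)|>\ep\Big)=-\infty .
\]
Since $h_N(0,0)=0$ and $|\pt_xh_N|\le1$, the claim follows from the Arzel\`a--Ascoli theorem.

(ii) By the Markov property and a translation, we may take $x=0$ and $s_0=0$. Let $Z$ be the expectation in question, let $\P'=Z^{-1}e^{bvQ_0(s)}\widetilde\P$, and let $S=\Ent(\P'|\widetilde\P)$. By \eqref{young},
\[
c_x\Psi(c_x'/c_x)\le2\tilde c_x\Psi(c_x'/\tilde c_x)+c_x(e^{\varphi_x}-1)^2 .
\]
So $K_n\le2S+C/v$ for $n=\lceil1/v\rceil$, and \eqref{mean} gives $v|\E'Q_0(s)|\le C(1+vS)$. Thus $\log Z=bv\E'Q_0(s)-S\le C|b|$ when $v$ is small.
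\end{proof}

The next proposition plays the role of the identity for $\frac d{dt}\int\rho u\,dx$ in \cite{LS}.

\begin{prop}\label{pair}
Let $\varphi$ be given by \eqref{phi}, with $\theta$ a $\delta$-corrector and $E$ supported in $\{|x|\le M\}$. Consider controlled laws on $[0,T]$ with $\limsup K/a_N\le\kappa<\infty$. Then
\begin{gather}
\frac1{a_N}\E'\int_0^T\sum_xc_x'\varphi_x\,ds=\E'[E,h_N]+o(1),\label{pair1}\\
\limsup\frac1{a_N}\Big|\E'\int_0^T\sum_xc_x\varphi_x\,ds\Big|\le C_M\|E\|_\infty\,\delta\sqrt\kappa .\label{pair2}
\end{gather}
\end{prop}

\begin{proof}
Note that $a_N=vN^2=v^2NT$ and $N=o(a_N)$. By \eqref{young}, the expected number of jumps in $\{|x|\le(M+1)N\}$ is $O(NT)$. Hence an error of $O(v/N)$ for each of these jumps has a total expectation of $O(N)$.

The expectation on the left of \eqref{pair1} is that of the sum of $\varphi_x$ over all the jumps. Up to such errors, the part $e$ of $\theta$ contributes $a_N[E,h_N]$ to this sum. The part $\nabla_0\Gamma_f$ contributes the sum of the jumps of $Y=v\sum_yE(s/T,y/N)\tau_yf$. The latter is $O(Nv)$, because both $Y$ and $\int_0^T|\pt_sY|ds$ are. This proves \eqref{pair1}.

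For \eqref{pair2}, write $c\theta=g-\tau_1g+c\omega$. After a summation by parts, the first two terms contribute $O(N)$. For the last one we use \eqref{diss2}, \eqref{diss1} and Proposition~\ref{leq}, with $n=\lceil MN\rceil$ and $G=c\omega^2$. They give the bound
\[
C_M\|E\|_\infty\,v\,\big((\delta^2+o(1))NT\big)^{1/2}\big((\kappa+o(1))a_N\big)^{1/2}.\qedhere
\]
\end{proof}

\subsection*{The comparison principle}
We extend $\sigma$ and $\Pi$ to continuous functions on $\R$ which are constant on $(-\infty,0]$ and on $[1,\infty)$. The proof below uses an exponential of the height, as in G\"artner's microscopic Hopf--Cole transformation \cite{Ga}, together with a corrector, as in the perturbed test function method of Evans \cite{Ev}. The exponential does not linearize the dynamics here. Instead, for a large exponent, the diffusion dominates the nonlinearity.

\begin{prop}\label{comp}
Assume the hypotheses of Theorem~\ref{main}, and let $\widetilde\P$ be driven by $(E,\theta_0)$. Let $w$ be smooth on $[0,1]\times\R$, with bounded first and second derivatives, and such that
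\[
\pt_tw\ge E\sigma(-\pt_xw),\qquad w(0,\cdot)\ge h_0\qquad\text{and}\qquad w\ge2|x|-C .
\]
Then $\sup_{t,x}\widetilde\E\,(h_N-w)_+(t,x)\to0$. If the first two inequalities are reversed and $w\le C-2|x|$, then $\sup_{t,x}\widetilde\E\,(w-h_N)_+(t,x)\to0$.
\end{prop}

\begin{proof}
Fix $\ep>0$. Since $\sigma$ is continuous and $\Pi$ is strictly increasing on $[0,1]$, there is $\gamma\ge1$ such that
\begin{equation}\label{gam}
\|E\|_\infty|\sigma(\rho)-\sigma(\rho')|-\gamma(\rho-\rho')(\Pi(\rho)-\Pi(\rho'))\le\ep\quad\text{for }\rho\in[0,1],\ \rho'\in\R .
\end{equation}
Let $\delta>0$, to be chosen later, and take $f,g,\alpha,\omega,\theta$ from Proposition~\ref{cell}. Write $\bar\rho=-\pt_xw$, and choose a smooth $p$ with bounded derivatives such that $|p-\Pi(\bar\rho)|\le\delta$. The constants $C$ may depend on $\gamma,w,E,\theta_0$, but not on $\delta$. The terms $O(\cdot)$ and $o(\cdot)$ may depend on $\delta$, and are uniform in the site, the time and the configuration.

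Define
\[
u_x=H_s(x)+\tau_xf-Nw(s/T,x/N),\qquad W_x=e^{\gamma vu_x},\qquad V=v\sum_xW_x .
\]
The sum converges by the growth of $w$. It has moments of all orders, since $|H_s(0)|$ is dominated by a Poisson variable. For $N$ large,
\begin{equation}\label{slow}
W_x\le CW_y\quad\text{if }|x-y|\le4/v .
\end{equation}

\emph{Step 1. The generator.} In this step $\bar\rho,p,E,\pt_tw$ are evaluated at $(s/T,y/N)$. Recall that $1/N=o(v)$.

Fix a bond $y$. Let $\bar u_x=u_x+\frac12\nabla_yu_x$ and $\overline W_y=e^{\gamma v\bar u_y}$, which are invariant under the exchange at $y$. Only boundedly many of the $\nabla_yu_x$ are nonzero, and their sum is $\tau_y\theta$. Hence
\begin{align*}
\nabla_y\sum_xW_x&=\overline W_y\sum_xe^{\gamma v(\bar u_x-\bar u_y)}\,2\sinh\big(\tfrac12\gamma v\nabla_yu_x\big)\\
&=\overline W_y\big[\gamma v\,\tau_y\theta+\gamma^2v^2\tau_y(\omega_1+\bar\rho\,\omega_2)+o(v^2)\big].
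\end{align*}
Here $\omega_1$ and $\omega_2$ are local forms. Indeed, $\nabla_yu_x$ is odd under the exchange, while $\bar u_x-\bar u_y$ is an invariant local function plus $(x-y)\bar\rho+O(1/N)$.

We multiply by $\tilde c_y=c_y(1+vE\tau_y\theta_0+O(v^2))$, sum over $y$, and substitute $c\theta=c\alpha+c\omega$ in the term of order $v$. To treat the part containing $c\alpha$, we use
\begin{gather*}
\overline W_y=W_y\big(1+\tfrac12\gamma v\,\tau_y(e+\nabla_0f)+O(v^2)\big),\\
\sum_yW_y\tau_y(c\alpha)=\sum_y(W_y-W_{y-1})(\tau_yg-p)+O(1/N)\sum_yW_y,\\
W_y-W_{y-1}=\gamma vW_y\big(\tau_y(\bar\rho-\eta_0+f-\tau_{-1}f)+o(1)\big).
\end{gather*}
If $\widetilde L$ is the generator of the driven process, the outcome is
\begin{equation}\label{gen}
(\pt_s+\widetilde L)V=\gamma v^2\sum_y\overline W_y\tau_y(c\omega)+v^3\sum_yW_y\big(\tau_yR+o(1)\big),
\end{equation}
where
\begin{align*}
R={}&\gamma^2\big[(\bar\rho-\eta_0+f-\tau_{-1}f)(g-p)+\tfrac12c\alpha(e+\nabla_0f)+c(\omega_1+\bar\rho\,\omega_2)\big]\\
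&+\gamma\big[Ec\,\theta\theta_0-\pt_tw\big].
\end{align*}

\emph{Step 2. The equilibrium average of $R$.} We apply \eqref{ibp} to $G=f+\sum_{y=1}^n\eta_y$ and let $n\to\infty$. This gives
\[
\tfrac12\av{c\alpha(e+\nabla_0f)}_\rho=-\Cov(g,-\eta_0+f-\tau_{-1}f).
\]
Since $\av{c\omega_i}_\rho=0$, the first bracket in $R$ has the mean $(\bar\rho-\rho)(\av g_\rho-p)$. By \eqref{cell1}, \eqref{cell2}, the inequality satisfied by $w$ and \eqref{gam}, we obtain, for all $\rho\in[0,1]$,
\begin{equation}\label{Rav}
\av R_\rho\le-\gamma^2(\rho-\bar\rho)(\Pi(\rho)-\Pi(\bar\rho))+\gamma E(\sigma(\rho)-\sigma(\bar\rho))+C\delta\le\gamma\ep+C\delta .
\end{equation}

\emph{Step 3. One time step.} Let $s_0\le s_1\le\min(s_0+v^{-2},T)$, and condition on the height at time $s_0$. Let $n=\lceil1/v\rceil$, and divide $\Z$ into blocks $B_z=[z-n,z+n]$. By Proposition~\ref{curr}(ii) and \eqref{slow},
\begin{equation}\label{W4}
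\widetilde\E\,W_y(s)^4\le CW_z(s_0)^4\quad\text{for }y\in B_z\text{ and }s\in[s_0,s_1].
\end{equation}
Over a time $v^{-2}$, the driven law centered at $z$ has $K_n\le C/v$. So Propositions~\ref{diss} and~\ref{leq} apply to each block, and the left side of \eqref{diss1} is at most $C/v$. The Cauchy--Schwarz inequality, \eqref{W4}, Proposition~\ref{leq} and \eqref{erg} give, for local $G$ and $k=1,2$,
\begin{equation}\label{wleq}
v^3\int_{s_0}^{s_1}\sum_{y\in B_z}\widetilde\E\big[W_y^k\tau_yG^{[\ell]}\big]ds\le\iota(N,\ell)\,W_z(s_0)^k,
\end{equation}
where $\lim_\ell\limsup_N\iota(N,\ell)=0$. The bound is uniform in $z$, $s_0$ and the configuration, because the sequence in Proposition~\ref{leq} is arbitrary.

The function $R$ is a linear combination of finitely many fixed local functions $G$, with coefficients which are bounded and Lipschitz in $y/N$. Also, $W_{y+1}/W_y=1+O(v)$. So, for fixed $\ell$, we may replace each $G$ by $A_\ell G$ in \eqref{gen}. By \eqref{wleq}, we may next replace $A_\ell G$ by $\av G_{\rho_\ell}$, and then \eqref{Rav} applies.

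In the same way, \eqref{wleq} with $k=2$ and $G=c\omega^2$ gives
\[
\int_{s_0}^{s_1}\sum_{y\in B_z}\widetilde\E\big[\overline W_y^2\tau_y(c\omega^2)\big]ds\le(C\delta^2+o(1))v^{-3}W_z(s_0)^2 .
\]
By \eqref{diss2}, the contribution of $B_z$ to the integrated expectation of the first term in \eqref{gen} is then at most
\[
\gamma v^2(C\delta+o(1))v^{-3/2}v^{-1/2}W_z(s_0)\le(C\delta+o(1))W_z(s_0).
\]
By \eqref{slow}, $\sum_zW_z(s_0)\le CV(s_0)$. Altogether,
\[
\widetilde\E V(s_1)\le(1+C\delta+o(1))V(s_0)+(\gamma\ep+C\delta)v^2\int_{s_0}^{s_1}\widetilde\E V(s)\,ds .
\]
We now choose $\delta$ so small that Gronwall's lemma gives $\widetilde\E V(s_1)\le e^{2\gamma\ep}V(s_0)$ for $N$ large.

\emph{Step 4. Iteration.} The interval $[0,T]$ is covered by $\lceil Nv\rceil$ steps. The assumptions on $w$ imply $V(0)\le CNv\,e^{o(Nv)}=e^{o(Nv)}$, and \eqref{slow} gives $W_x\le CV$. By Jensen's inequality,
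\[
\widetilde\E(u_x)_+\le(\gamma v)^{-1}\log(1+\widetilde\E W_x)\le(2\ep+o(1))N .
\]
Since $\ep$ is arbitrary, the first claim follows. For the second, we define $W_x$ with $-\gamma$ in place of $\gamma$. The final bound in \eqref{Rav} and the rest of the argument are unchanged.
\end{proof}

\section{The convergence--The proof of Theorem~\ref{main}}

In view of Proposition~\ref{curr}(i), it is enough to estimate the probabilities of small neighborhoods of each $h\in\cX$. The full principle and the compactness of the sublevel sets then follow from \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}. The upper bound comes from duality. For the lower bound, we first show that the driven evolution stays close to the target, and then read off its cost from Proposition~\ref{pair}.

\begin{proof}[The proof of Theorem~\ref{main}]
\emph{The upper bound.} Suppose that, along a subsequence, there are balls $B_N$ shrinking to $h$ with $\P(h_N\in B_N)\ge e^{-\kappa a_N}$. We must show that $I(h)\le\kappa$. Clearly $h(0,\cdot)=h_0$. The law $\P'=\P(\cdot|h_N\in B_N)$ is controlled and has $K\le\kappa a_N$.

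Let $E$ be a field and $\theta$ a $\delta$-corrector. We apply \eqref{young} with $y=\varphi_x$, expand the exponential, and use Proposition~\ref{pair}. This gives
\[
[E,h]\le\kappa+C_E\delta\sqrt\kappa+\limsup\frac1{2NT}\int_0^T\sum_xE(s/T,x/N)^2\,\E'[\tau_x(c\theta^2)]\,ds .
\]
Since $E$ is smooth, $c\theta^2$ may be replaced by $A_\ell(c\theta^2)$. By \eqref{cell2},
\[
A_\ell(c\theta^2)\le\hs(\rho_\ell)+\delta^2+(c\theta^2)^{[\ell]} .
\]
By Proposition~\ref{leq} and \eqref{erg}, the contribution of the last term vanishes as $N\to\infty$ and then $\ell\to\infty$. Jensen's inequality gives $\E'\hs(\tau_x\rho_\ell)\le\hs(\E'\tau_x\rho_\ell)$.

As a function of $(s/T,x/N)$, $\E'\tau_x\rho_\ell$ converges weakly to $-\pt_xh$. Indeed, $h_N\to h$ under $\P'$, and the bound on the number of jumps in the proof of Proposition~\ref{pair} shows that the interpolation changes the rescaled height by $O(1/N)$ in mean in $L^1_{\rm loc}$. The concave functional $\rho\mapsto\iint E^2\hs(\rho)$ is weakly upper semicontinuous. Letting $\delta\to0$, we find
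\[
[E,h]-\frac12\iint E^2\hs(-\pt_xh)\le\kappa ,
\]
and we conclude by \eqref{dual}.

\smallskip
\emph{The lower bound.} By Proposition~\ref{relax}, it suffices to show that, for every tame $h$ and every open $B\ni h$,
\begin{equation}\label{low}
\liminf a_N^{-1}\log\P(h_N\in B)\ge-\cA_\sigma(h).
\end{equation}
Let $E=j/\sigma(\rho)$ where $j\neq0$, and $E=0$ elsewhere. Then $E$ is bounded and $\cA_\sigma(h)=\frac12\iint Ej$. Choose $M$ such that $j$ is supported in $\{|x|\le M-1\}$ and $B$ contains every element of $\cX$ which is close enough to $h$ on $[0,1]\times[-M,M]$.

Let $h^k$ be a mollification of $(1-1/k)h-x/2k$, extended to be constant in time outside $[0,1]$. Before the mollification, the ratios $j/\sigma(\rho)$ of these functions converge boundedly to $E$, because $h$ is tame. For fixed $k$, the density is bounded away from $0$ and $1$. So, if the mollification radius is small enough, $\pt_th^k/\sigma(-\pt_xh^k)\to E$ in $L^2$. Hence there are fields $E^k$, supported in $\{|x|\le M\}$, and numbers $\ep_k\to0$ such that $E^k\to E$ in $L^2$,
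\[
|\pt_th^k-E^k\sigma(-\pt_xh^k)|\le\ep_k\ \text{ everywhere},\quad\text{and}\quad|h^k-h|\le\ep_k\ \text{ for }|x|\le M+1 .
\]

Let $\theta$ be a $\delta$-corrector, and let $\widetilde\P$ be driven by $(E^k,\theta)$. Its relative entropy is
\[
K=\Ent(\widetilde\P|\P)=\frac12\widetilde\E\int_0^T\sum_xc_x\varphi_x^2\,ds+o(a_N),
\]
and $\kappa=\limsup K/a_N$ is finite. By Proposition~\ref{curr}(i) and the entropy inequality, $h_N$ is tight under $\widetilde\P$.

Choose a smooth $b:\R\to[0,\infty)$, with bounded derivatives, which vanishes on $[-M,M]$ and satisfies $b(x)\ge4(|x|-M-1)$. Proposition~\ref{comp} applies to the barriers
\[
w^\pm=h^k\pm\big(\ep_k(1+t)+b(x)\big),
\]
since $E^k$ and $\pt_th^k$ vanish for $|x|\ge M$. Therefore
\begin{equation}\label{lln}
\sup_{t\in[0,1],\,|x|\le M}\widetilde\E\big(|h_N-h|(t,x)-3\ep_k\big)_+\to0 .
\end{equation}
Together with the tightness, this gives $\widetilde\P(h_N\in B)\to1$ when $k$ is large. The entropy inequality $\log\P(h_N\in B)\ge-(K+1)/\widetilde\P(h_N\in B)$ then shows that the left side of \eqref{low} is at least $-\kappa$.

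It remains to estimate $\kappa$. Let $E^\flat$ be a field supported in $\{|x|\le M\}$ with $\|E^\flat\|_\infty\le\|E\|_\infty$, and let $\varphi^\flat$ be given by \eqref{phi} for $(E^\flat,\theta)$. Since $(\tilde c_x-c_x)\varphi^\flat_x=c_x\varphi_x\varphi_x^\flat+O(v^3)$, we have
\[
2K\le\widetilde\E\int_0^T\sum_x(\tilde c_x-c_x)\varphi_x^\flat\,ds+a_N\big(C_\theta\|E^k\|_{L^2}\|E^k-E^\flat\|_{L^2}+o(1)\big).
\]
Proposition~\ref{pair} and \eqref{lln} now yield
\[
2\kappa\le\iint E^\flat j+C_{E^\flat}\,\ep_k+C_M\|E\|_\infty\,\delta\sqrt\kappa+C_\theta\|E^k\|_{L^2}\|E^k-E^\flat\|_{L^2}.
\]
We let $k\to\infty$, then $E^\flat\to E$ in $L^2$, and finally $\delta\to0$. In this limit $\limsup\kappa\le\frac12\iint Ej$, which proves \eqref{low}.
\end{proof}

\section{The extreme currents and the proof of Theorem~\ref{main2}}

We place Theorem~\ref{main2} in the context of earlier work, and then give its proof.

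\subsection*{A short discussion about current fluctuations}
On the diffusive scale, the large deviation principle for the density of the symmetric exclusion process is due to Kipnis, Olla and Varadhan \cite{KOV}. Bertini, Faggionato and Gabrielli \cite{BFG} treated non-gradient lattice gases on a torus. These results keep $T/N^2$ fixed.

For the symmetric exclusion process on $\Z$, Sethuraman and Varadhan \cite{SV} proved large deviation principles for the current and for a tagged particle on the scale $\sqrt T$. For deterministic initial data they obtained cubic upper and lower bounds on the rates, with constants that do not match. Exact formulae for Bernoulli initial data are due to Derrida and Gerschenfeld \cite{DG1} and to Imamura, Mallick and Sasamoto \cite{IMS}, and they rely on integrability. The system \eqref{EL} with $\sigma=2\rho(1-\rho)$ and flat initial data was solved by the hodograph method in \cite{MS} and by Vilenkin, Meerson and Sasorov \cite{VMS}, under the hypothesis that the diffusion can be neglected. Theorem~\ref{main2} justifies this hypothesis.

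The closest result to Theorem~\ref{main} that we know is the work of Kotowski and Vir\'ag \cite{KV} on the interchange process at times $N^a$, $1<a<2$. They prove a general upper bound in terms of the kinetic energy, and a lower bound for a class of incompressible Euler flows. At the level of functionals, the relaxation of costs of the type \eqref{visc} as $\ep\to0$ was studied by Bellettini, Bertini, Mariani and Novaga \cite{BBMN}.

Our proof uses that the occupation numbers are bounded. Some restriction of this kind is expected to be necessary, since a different tail is predicted in \cite{MS} for models of heat conduction with a convex, unbounded mobility.

\subsection*{The proof of Theorem~\ref{main2}}
\begin{proof}
Under $\P_\eta$, $h_N(0,\cdot)$ converges locally uniformly to the step $h_0$, and $\{Q_0(T)\ge N\}=\{h_N(1,0)\ge1\}$. So (i) follows from Theorem~\ref{main} and Proposition~\ref{step}(i). Since the particles keep their order, $\{X(T)>N\}=\{h_N(1,1)>0\}$, and (iv) follows in the same way.

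For (iii), a minimizer exists because $I$ has compact sublevel sets, and it is unique by Proposition~\ref{step}(iii). If $B$ is an open neighborhood of it, the infimum of $I$ over the closed set $\{h(1,0)\ge1\}\setminus B$ is strictly larger than $\Phi(\rho_-,\rho_+)$. The claim follows from the upper bound of Theorem~\ref{main} and (i).

For (ii), let $p_N(\eta)=\P_\eta(Q_0(T)\ge N)$, and choose $\eta^{(N)}$ with $p_N(\eta^{(N)})\ge\int p_N\,d\nu$. Every subsequence has a further subsequence along which the rescaled initial heights converge locally uniformly. Theorem~\ref{main} and Proposition~\ref{step}(ii) give
\[
\limsup a_N^{-1}\log\P_\nu(Q_0(T)\ge N)\le-\Phi(1,0).
\]

For the opposite inequality, choose integers $n_N$ with $N\ll n_N\ll a_N$. Let $\mathcal C_N$ be the set of configurations equal to $1$ on $[-n_N,0]$ and to $0$ on $[1,n_N]$. There is $\eta^{(N)}\in\mathcal C_N$ such that
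\[
\int p_N\,d\nu\ge\nu(\mathcal C_N)\,p_N(\eta^{(N)})\ge e^{-Cn_N}p_N(\eta^{(N)}).
\]
The rescaled heights of these configurations converge locally uniformly to $x_-$. By Theorem~\ref{main} and Proposition~\ref{step}(i), $a_N^{-1}\log p_N(\eta^{(N)})\to-\Phi(1,0)$, and (ii) follows.
\end{proof}

\end{document}
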